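\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Null structure and global regularity for DKG]{Null structure and
large data global regularity for the Dirac-Klein-Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirac-Klein-Gordon (DKG) system in $1+3$ dimensions has a
global smooth solution for all smooth data, with no restriction on their size
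or symmetry. The null structure of the system gives a bound on the scalar field
along timelike curves in terms of the charge alone. From this we deduce that a
singularity would produce a nonzero solution of the massless system which emits
no radiation. We show that such a solution is static, and then exclude it by a
Pohozaev identity.
\end{abstract}

\maketitle

\section{Introduction}

The Dirac-Klein-Gordon (DKG) system for a spinor field
$\psi:\R^{1+3}\to\C^4$ and a scalar field $\phi:\R^{1+3}\to\R$ is
\begin{equation}\label{DKG}
\left\{
\begin{aligned}
 &(-i\gamma^\mu\partial_\mu+M)\psi=g\phi\psi, \qquad (M\ge0,\ g>0)\\
 &(\square+m^2)\phi=g\bar\psi\psi. \qquad (\square=\partial_t^2-\Delta,\ m\ge0)
\end{aligned}
\right.
\end{equation}
Here $\gamma^\mu$ are the Dirac matrices for the metric
$\operatorname{diag}(1,-1,-1,-1)$, and $\bar\psi=\psi^\dagger\gamma^0$. We
prescribe $\psi$, $\phi$ and $\partial_t\phi$ at $t=0$, and ask whether smooth
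data always give a solution which is smooth for all time. The energy of
\eqref{DKG} has no sign, so the only obvious a priori bound is the conservation
of the charge $\norm{\psi(t)}_{L^2}^2$.

In one and two space dimensions the charge is subcritical, and global regularity
was proved by Chadam \cite{Ch} and by Gr\"unrock and Pecher \cite{GP},
respectively. In three dimensions it is critical. D'Ancona, Foschi and Selberg
\cite{DFS}, who single out global regularity as the basic problem for DKG, found
the complete null structure of the system and proved local well-posedness in
$H^\ep\times H^{1/2+\ep}\times H^{-1/2+\ep}$ for every $\ep>0$. Small solutions
are global under various assumptions on the masses and the data; see Bejenaru
and Herr \cite{BH}, Wang \cite{Wa}, Candy and Herr \cite{CH1} and Borges
\cite{Bo}. Large global solutions are known near the class of Chadam and Glassey
\cite{CG}, for which $\bar\psi\psi=0$ (see \cite{Ba,CH3}), and when the spinor
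is small \cite{CDLZ}. Conditional results are proved in \cite{CH2}. The general
case has remained open; see the survey of the literature in \cite{Bo}. We prove:

\begin{theorem}\label{Thm1}
For all $M,m\ge0$, $g>0$ and all $C^\infty$ initial data, DKG has a unique
$C^\infty$ solution on $\R^{1+3}$.
\end{theorem}

The starting point is to measure $\phi$ by the supremum of $\int|\phi|\,d\tau$
over timelike curves, $\tau$ being proper time. In this norm, the field created
inside a forward light cone by sources outside it is bounded by the charge. This
replaces the missing conservation law for $\phi$. If Theorem \ref{Thm1} fails,
an induction on the charge gives a solution of the massless system whose charge
stays near a timelike curve (Section \ref{Trapped}). An energy identity produces
such a solution for which $\phi$ does not radiate either (Section
\ref{Radiation}). This solution is smooth and behaves like a symbol at spatial
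infinity (Section \ref{Exterior}). Comparing it with its translates, we find
that it is static, and therefore zero (Section \ref{Final}). Two estimates from
Fourier analysis are postponed to Section \ref{Fourier}.

Several ideas are borrowed. The scheme of induction, compactness and rigidity is
that of Bourgain \cite{Bou} and Kenig and Merle \cite{KM}. Lemma \ref{Channel}
is a version of the channels of energy of Duyckaerts, Kenig and Merle
\cite{DKM}. Unique continuation from infinity was used to prove stationarity by
Alexakis and Schlue \cite{AS}, and our Carleman weight is the one of Alexakis
and Shao \cite{ASh}. Related norms along curves appear in the work of Dong and
Zhao \cite{DZ} on blow-up for the cubic Dirac equation. Section \ref{Fourier}
uses the bilinear estimate of Wolff \cite{Wo} and Tao \cite{Ta}, and norms in
the style of \cite{MVV}.

The proof is by contradiction. It gives no rate for the growth of the solution,
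and we do not discuss scattering.

\section{Preliminaries}

We may take $g=1$. From now on $x=(t,\mathbf x)$ is a point of spacetime,
$r=|\mathbf x|$, $e_0=(1,0)$, and $x\cdot y$, $x^2=x\cdot x$ refer to the
Minkowski metric. We write $x\le y$ (or $x\ll y$) if $y-x$ is future causal (or
future timelike). The closed solid cones with vertex $a$ are $J^\pm(a)$, and for
$a\le b$ we put
\begin{gather*}
 D(a,b)=\{a\ll x\ll b\},\qquad D'(a,b)=(J^+(a)\cup J^-(b))^c,\\
 E(a,b)=(J^-(a)\cup J^+(b))^c,\qquad E(a)=E(a,a).
\end{gather*}
We call $D(a,b)$ a \emph{diamond}. All these sets are causally convex. Curves
are timelike and piecewise $C^1$. The letters $C$ and $\delta$ stand for large
and small positive constants which may change from line to line.

Put $\D=-i\slashed\partial$. The massless system
\begin{equation}\label{massless}
 \D\psi=\phi\psi,\qquad \square\phi=\bar\psi\psi
\end{equation}
is conformally invariant, with weights $3/2$ for $\psi$ and $1$ for $\phi$. A
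\emph{change of frame} is a composition of a translation, a proper orthochronous
Lorentz transformation and a dilation. For $v\ge0$ let
$|\psi|_v^2=\bar\psi\slashed v\psi$. Then
\begin{gather}
 |\bar\xi\slashed v\psi|\le|\xi|_v|\psi|_v,\qquad
 \sqrt{v^2}\,|\bar\xi\psi|\le|\xi|_v|\psi|_v,\label{CS}\\
 \partial_\mu(\bar\xi\gamma^\mu\psi)
 =i(\bar\xi\,\D\psi-\overline{\D\xi}\,\psi).\label{div}
\end{gather}

Let $n=(1,\omega)$, $\omega\in S^2$. Free Dirac waves, always denoted by $\eta$,
have the form
\begin{equation}\label{plane}
 \eta(x)=\int_{S^2}\partial_sA(n\cdot x,\omega)\,d\omega,\qquad \slashed nA=0,
\end{equation}
where $\norm A_{L^2}$ is a constant multiple of
$\norm\eta_2:=\norm{\eta(0)}_{L^2}$. We call $A$ the \emph{profile}. The
retarded and advanced inverses $G$, $G^*$ of $\square$ satisfy
$(G-G^*)F=\Phi[\Rad F]$, where
$$
 \Rad F(s,\omega)=\int F(x)\,\delta_0(s-n\cdot x)\,dx,\qquad
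 \Phi[f](x)=-\frac1{8\pi^2}\int_{S^2}\partial_sf(n\cdot x,\omega)\,d\omega .
$$
Recall the strong Huygens principle: sources in $J^-(a)$ do not affect $GF$ in
the interior of $J^+(a)$.

\begin{definition}
A \emph{clock} is a function $S:\R^{1+3}\to[0,1]$ which is nondecreasing for
$\le$. Its gradient is a future causal measure, whose absolutely continuous part
we call $\partial S$. Put
\begin{gather*}
 \norm\psi_X^2=\sup_S\int|\psi|_{\partial S}^2\,dx,\qquad
 \norm\psi_Y=\norm\psi_X+\norm{\D\psi}_{X^*},\\
 \norm V_\Gamma=\inf\bigl\{A:|V|\le A\sqrt{(\partial S)^2}
 \text{ a.e.\ for some clock }S\bigr\}.
\end{gather*}
Here $X^*$ and $Y^*$ are the dual norms for the pairing $\int\bar\xi H$, with
$\xi\in C_c^\infty$, and $\norm F_{\Gamma^*}$ is the supremum of $\int|FV|$ over
$\norm V_\Gamma\le1$. We write $\norm\psi_{X(U)}=\norm{\one_U\psi}_X$, and so on.
\end{definition}

By Fatou's lemma it is enough to use smooth clocks in the definition of $X$. The
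norms are conformally invariant and lower semicontinuous under weak convergence.
Clocks on causally unrelated sets can be glued, so $\norm\cdot_X^2$ is additive
over such sets.

\begin{lemma}\label{Basic}
\begin{enumerate}
\item $\int|V\bar\xi\psi|\le\norm V_\Gamma\norm\xi_X\norm\psi_X$. For fixed $V$
and $\psi$, the integral $\int V\bar\xi\psi$ is continuous in $\xi$ under weak
convergence with bounded $X$ norm.
\item $\norm V_\Gamma$ is the supremum of $\int_{\mathcal C}|V|*k\,d\tau$ over
curves $\mathcal C$ and mollifiers $k\ge0$. For continuous $V$ one may omit $k$.
\item Multiplication by a clock is bounded on $Y$. If $U$ is open and causally
convex, then $\norm{\one_U\psi}_Y\lesssim\norm\psi_{X(U)}+\norm{\D\psi}_{X^*(U)}$.
\item We have $\norm\eta_Y=\norm\eta_2$ and
\begin{equation}\label{trace}
 \norm\xi_X^2\le2\norm\xi_{L^2}\norm{\D\xi}_{L^2}.
\end{equation}
The retarded and advanced inverses of $\D$ map $X^*\to Y$ and $Y^*\to X$. If
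$\xi\in Y$, the free wave which agrees with $\xi$ at time $t$ has quadratic
variation $\lesssim\norm\xi_Y$ in $t$. In particular it has one-sided limits in
$L^2$.
\item Let $\psi\in X$ and $\D\psi=V\psi+H$ with $V\in\Gamma\cap L^2_{\rm loc}$
real. If this holds in an open future set $P\supset\{t>T\}$, then
$$
 \norm\psi_{X(P)}\le\lim_{t\to\infty}\norm{\psi(t)}_{L^2}+2\norm H_{X^*(P)}.
$$
If it holds with $H=0$ in a diamond $D\ni a$, then
$\norm\psi_{X(D)}=\norm\psi_{X(D\cap E(a))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{CS} and weak convergence in the Hilbert space with
norm $(\int|\cdot|^2_{\partial S})^{1/2}$. One inequality in (2) follows from the
concavity of $\sqrt{v^2}$ and the reversed Cauchy-Schwarz inequality. For the
other, let $S(x)$ be the supremum of $\int|V|*k\,d\tau$ over curves ending at
$x$. Then $v\cdot\partial S\ge\sqrt{v^2}\,|V|*k$ for every $v\ge0$, and we pass
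to a weak limit as $k$ shrinks. For smooth clocks (3) follows from \eqref{CS}.
The rest of (3) follows by weak limits, since $\one_U$ is a limit of products
$S_1(1-S_2)$ supported in $U$.

The inequalities in (4) and (5) are obtained by integrating \eqref{div} against a
clock, and $Y^*\to X$ is dual to $X^*\to Y$. For rough $V$ one mollifies and
uses (1). Both sides of the last identity are the square root of the flux
through a Cauchy surface of $D$ containing $a$. The quadratic variation is
bounded by duality, since
$\norm{\sum\one_{I_i}(t)\eta_i}_X^2\le\sum\norm{\eta_i}_2^2$ for disjoint
intervals $I_i$.
\end{proof}

The next lemma, together with Lemma \ref{Basic}(1), reduces multilinear
estimates in $Y$ to free waves.

\begin{lemma}\label{Atoms}
The unit ball of $Y$ lies in a fixed multiple of the closed convex hull, in
$L^2_{\rm loc}$, of the functions $\one_P\eta$, where $P$ is a future set and
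$\norm\eta_2\le1$.
\end{lemma}

\begin{proof}
Let $H\in L^2$ have compact support, and suppose
$|\int_P\bar H\eta|\le\norm\eta_2$ for all $P$ and $\eta$. By \eqref{div}, the
advanced solution of $\D\chi=H$ has flux at most $1$ through every Cauchy
surface, so $\norm\chi_X\le1$ by the coarea formula. Thus
$|\int\bar H\xi|\le\norm{\D\xi}_{X^*}$ for compactly supported $\xi$. Now apply
Lemma \ref{Basic}(3) and the Hahn-Banach theorem.
\end{proof}

\begin{lemma}\label{Channel}
There is an operator $\mathcal G$, bounded $X^*\to Y$ and $Y^*\to X$ and
commuting with rotations and dilations, with the following properties. If
$U=E(a,b)$ with $a\le0\le b$, and $\xi\in Y$ has compact support, then
$\xi=\mathcal G(\one_U\D\xi)$ in $U$. The radiation fields of $\mathcal GH$
vanish on the parts of null infinity which bound $E(0)$.
\end{lemma}

\begin{proof}
Let $\eta_H=(\D^{-1}_{\rm ret}-\D^{-1}_{\rm adv})H$, let $\Pi$ multiply profiles
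by $\one_{s<0}$, and put $\mathcal GH=\D^{-1}_{\rm ret}H-\Pi\eta_H$. Its incoming
profile is supported in $s\le0$ and its outgoing profile in $s\ge0$. Split
$\D\xi=H_-+H+H_+$ according to the sets $J^-(a)$, $U$, $J^+(b)$. The waves
$\eta_{H_-}$, $\eta_H$, $\eta_{H_+}$ add up to zero, and the profile of
$\eta_{H_\pm}$ is supported in $\pm s\ge0$. Hence $\eta_{H_-}=-\Pi\eta_H$, while
$\xi=\D^{-1}_{\rm ret}H+\eta_{H_-}$ in $U$.
\end{proof}

\section{Null structure}

We use the null structure of $\bar\psi\psi$ in several forms. The first gives
weak continuity. Sobolev norms are taken in spacetime unless stated otherwise.

\begin{lemma}\label{DivCurl}
If $\norm{\xi_1}_Y,\norm{\xi_2}_Y\le1$ and both are supported in a unit ball,
then $|\int\bar\xi_1\xi_2|\lesssim\norm{\xi_1}_{H^{-1}}^\delta$.
\end{lemma}

\begin{proof}
By \eqref{trace} and duality, the part of $\D\xi_i$ with spacetime frequency
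$|q|\approx N$ is $O(N^{1/2})$ in $L^2$. Choose a bounded vector $e=e(q)$ with
$e\cdot q=|q|$, so that $2|q|=\slashed e\slashed q+\slashed q\slashed e$. By
Plancherel's theorem these frequencies contribute $O(N^{-1/2})$. The frequencies
below $N$ contribute $O(N\norm{\xi_1}_{H^{-1}})$.
\end{proof}

The second is the inequality
$\norm{\bar\xi\psi}_{\Gamma^*}\le\norm\xi_X\norm\psi_X$ of Lemma \ref{Basic}.
Combined with the next lemma it gives the a priori bound mentioned in the
introduction.

\begin{lemma}\label{Cut}
If $F$ vanishes in $J^+(a)$, then
$\norm{GF}_{\Gamma(J^+(a))}\lesssim\norm F_{\Gamma^*}$. If $F$ is supported in
$J^-(a)$, then $\norm{GF}_{\Gamma(J^-(a)^c)}\lesssim\norm F_{\Gamma^*}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Basic}(2), duality and time reversal, it suffices to bound the
integral of the kernel of $G$ over a pair of curves, one inside and one outside
$J^-(0)$. Let $y\notin J^-(0)$. Let $x$ be the point of the inner curve for
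which $k=y-x$ is future null, let $u$ be the unit tangent at $x$, and put
$R=u\cdot k$, $\mathsf n=k/R$. The field of the inner curve at $y$ is
$1/(4\pi R)$, and $\mathsf n$ is the gradient of the proper time of $x$ as a
function of $y$.

Fix $Z\ge0$, $Z\ne0$. Use the function $\theta(z)=Z\cdot z$ if $Z\cdot y>0$, and
$\theta(z)=z^2/(Z\cdot z)$ if $Z\cdot y<0$. In both cases $\partial\theta\ge0$,
the numbers $\theta(y)$ and $\vartheta=-\theta(x)$ are positive, and with
$d=\theta(y)+\vartheta$ one computes
\begin{equation}\label{mobius}
 k\cdot\partial\theta(y)=\varrho d,\qquad k\cdot\partial\theta(x)=d/\varrho .
\end{equation}
Here $\varrho=1$ in the first case and $\varrho=(Z\cdot x)/(Z\cdot y)$ in the
second. Put $\dot\theta=u\cdot\partial\theta(x)$. Since $k\le2Ru$, we get
$2\dot\theta\,\mathsf n\cdot\partial\theta(y)\ge d^2/R^2$. The bounded function
$S(y)=\arctan\sqrt{\theta(y)/\vartheta}$ satisfies
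\begin{equation}\label{clock}
 \partial S=\frac1{2d}\Bigl(\sqrt{\vartheta/\theta}\,\partial\theta(y)
 +\sqrt{\theta/\vartheta}\,\dot\theta\,\mathsf n\Bigr),
 \qquad\text{hence}\qquad \frac1R\le2\sqrt{(\partial S)^2}.
\end{equation}
So the integral of $1/R$ over the outer curve is at most $2\pi$.
\end{proof}

To measure concentration, fix a bump function $\chi$. For a Lorentz
transformation composed with a dilation, $g$, put
$$
 \beta_g(\xi)=\sup_a\norm{\chi(\cdot-a)\,g\xi}_{H^{-1}},\qquad
 \beta(\xi)=\sup_g\beta_g(\xi)\lesssim\norm\xi_X .
$$
For a bounded sequence in $X$, $\beta(\xi_\nu)\to0$ if and only if $\xi_\nu$
tends weakly to zero in every sequence of frames. Besov norms of functions of
$(s,\omega)$ are taken in $s$, with values in $L^2(S^2)$.

\begin{theorem}\label{Thm2}
If $\norm{\psi_j}_Y\le1$ for $j=1,\dots,4$, then
\begin{align}
 \norm{G(\bar\psi_1\psi_2)}_\Gamma&\lesssim1,\label{B1}\\
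 \norm{\Rad(\bar\psi_1\psi_2)}_{\dot B^{1/2}_{2,1}}&\lesssim1,\label{B2}\\
 \Bigl|\int G(\bar\psi_1\psi_2)\,\bar\psi_3\psi_4\Bigr|
 &\lesssim\min_j\beta(\psi_j)^\delta.\label{B3}
\end{align}
\end{theorem}

\begin{proof}[Proof of \eqref{B1}]
Consider first two free waves with smooth, compactly supported profiles. Since
$2n\cdot n'=|\omega-\omega'|^2$,
$$
 G(\bar\eta_1\eta_2)(x)=\iint
 \frac{\overline{A_1}(n\cdot x,\omega)A_2(n'\cdot x,\omega')}
 {|\omega-\omega'|^2}\,d\omega\,d\omega' .
$$
As $\slashed nA_1=\slashed n'A_2=0$, the numerator is
$O(|\omega-\omega'||A_1||A_2|)$; this is the cancellation of \cite{DFS}. By the
Hardy-Littlewood-Sobolev inequality on $S^2$, the integral is bounded by the
product of the $L^{4/3}_\omega$ norms. For a unit timelike $u$ we have
$\int(n\cdot u)^{-2}d\omega=4\pi$, so
$$
 \norm{A(n\cdot x,\omega)}_{L^{4/3}_\omega}^2
 \lesssim\int|A(n\cdot x,\omega)|^2\,(n\cdot u)\,d\omega .
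$$
Along a curve with tangent $u$ we have $(n\cdot u)\,d\tau=d(n\cdot x)$, so the
right hand side has integral at most $\norm A^2_{L^2}$.

By Lemma \ref{Atoms} it remains to treat $G(\one_PF)$ with $F=\bar\eta_1\eta_2$.
This vanishes outside $P$. A curve in $P$ starting at $a$ stays in
$J^+(a)\subset P$, and we apply Lemma \ref{Cut} to
$GF-G(\one_PF)=G(\one_{P^c}F)$.
\end{proof}

Estimates \eqref{B2} and \eqref{B3} are proved in Section \ref{Fourier}, along
with the facts that
\begin{equation}\label{beta}
 \beta_g(S\xi)\lesssim\beta_g(\xi)^\delta\quad(\norm\xi_X\le1),\qquad
 \lim_{T\to\infty}\beta(\one_{t>T}\eta)=0
\end{equation}
for clocks $S$ and free waves $\eta$. Applying \eqref{B2} to
$\one_{t<T}\bar\psi_1\psi_2$, we see that $G(\bar\psi_1\psi_2)$ has Cauchy data
bounded in $\dot H^{1/2}\times\dot H^{-1/2}(\R^3)$ at all times. In particular,
on every unit ball $B$,
\begin{equation}\label{B4}
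 \norm{G(\bar\psi_1\psi_2)}_{H^{1/4}(B)}\lesssim1.
\end{equation}

\section{Trapped solutions}\label{Trapped}

A \emph{chain} is a sequence of points with $x_k\ll x_{k+1}$. We abbreviate
$D(x_j,x_k)$ to $D_{j,k}$, and likewise for $D'$ and $E$, and put
$\Omega=\bigcup D_{j,k}$.

\begin{definition}
A \emph{trapped solution} is a chain $(x_k)_{k\in\mathbb Z}$ and a spinor $\psi$
vanishing outside $\Omega$ such that, with $F=\bar\psi\psi$ and $\phi=GF$,
\begin{itemize}
\item[(T1)] $\D\psi=\phi\psi$ in $\Omega$, and
$\norm\phi_{\Gamma(\Omega\cap E_{j,k})}\le A(1+k-j)$;
\item[(T2)] $\norm\psi_X\le A$, and $\norm\psi_{X(D'_{j,k})}\le\epsilon(k-j)$;
\item[(T3)] $\norm\psi_{X(D_{k,k+1})}\ge1/A$.
\end{itemize}
Here $A$ is a constant and $\epsilon(l)\to0$ as $l\to\infty$.

An \emph{approximating sequence} consists of chains $(x_k^\nu)$ whose index sets
exhaust $\mathbb Z$, spinors $\psi_\nu$ vanishing outside $\Omega_\nu$, and real
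functions $\phi_\nu$. For fixed $j,k$ we require (T1)--(T3), with errors $o(1)$
in the inequalities, and
$\norm{\phi_\nu-G(\bar\psi_\nu\psi_\nu)}_{\Gamma(D^\nu_{j,k})}\to0$.
\end{definition}

\begin{lemma}\label{Threshold}
If Theorem \ref{Thm1} is false, there is an approximating sequence.
\end{lemma}

\begin{proof}
By finite speed of propagation and time reversal, some compactly supported data
have a finite maximal time of existence $T>0$. The Klein-Gordon and wave kernels
differ by a bounded function supported in the cone. Thus on $0<t<T$ we have
$\D\psi=V\psi$, where $V=\phi-M=G(\one_{t>0}F)+V_0$, and $V_0$ is bounded by
conservation of charge.

We claim that $\norm V_{\Gamma(0<t<T)}=\infty$. Otherwise $\psi(t)$ converges in
$L^2$ as $t\to T$, by Lemma \ref{Basic}(4). For $t_0$ near $T$ we can then cover
the support of $\psi$ in $t_0<t<T$ by finitely many truncated backward cones $U$
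with $\norm{\one_U\psi}_Y\le\ep$. By \eqref{B1}, on the part of $U$ below any
time $T'<T$,
$$
 \norm{\nabla V}_\Gamma\le C_{t_0}+C\ep\norm{\nabla\psi}_Y,\qquad
 \norm{\nabla\psi}_Y\le C_{t_0}+C\ep\norm{\nabla V}_\Gamma ,
$$
where $C$ does not depend on $\ep$ or $T'$; the second inequality uses that $V$
is real. So $\psi$ is bounded in $H^1(\R^3)$. Then $F$ is bounded in
$L^2(\R^3)$, and $(\phi,\partial_t\phi)$ in $H^1\times L^2$. The local theory in
$H^{1/2}\times H^1\times L^2$ \cite{DFS}, with persistence of regularity,
continues the solution past $T$. This proves the claim.

Let $\mathcal S(Q,A)$ be the class of smooth solutions of $\D\psi=V\psi$ on the
closure of a diamond $D$, with $V$ real and continuous,
$\norm\psi^2_{X(D)}\le Q$, and $\norm{V-G(\one_DF)}_{\Gamma(D)}\le A$. We call
$V-G(\one_DF)$ the external field. By Lemma \ref{Cut}, restriction to a smaller
diamond increases $A$ by at most $CQ$. Let $Q_*$ be the infimum of those $Q$ for
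which $\norm V_{\Gamma(D)}$ is unbounded on $\mathcal S(Q,A)$ for some $A$. By
the claim, $Q_*<\infty$.

Take a curve on which $\int|V|\,d\tau$ is within $\ep$ of its supremum, and mark
points $x_k$ at unit increments of this integral. Then
\begin{equation}\label{geodesic}
 k-j\le\norm V_{\Gamma(D_{j,k})}\le k-j+\ep .
\end{equation}
The $\Gamma$ norms of the external field on consecutive diamonds add up to at
most $A$. If $\norm V_\Gamma>2A+2$, this norm is at most $1/2$ on some
$D_{k,k+1}$, and there \eqref{B1} and Lemma \ref{Cut} give $1\le1/2+CQ$. Hence,
for an absolute constant $Q_0>0$,
\begin{equation}\label{small}
 \norm V_{\Gamma(D)}\le2A+2\quad\text{on }\mathcal S(Q_0,A),
\end{equation}
and $Q_*\ge Q_0$.

Now choose an element of $\mathcal S(Q_*+1/\nu,A_\nu)$ with $\norm V_\Gamma$ so
large that, after shifting indices, the external field has norm at most $1/\nu$
on $\Omega_\nu=D_{-\nu,\nu}$. Every subdiamond of $\Omega_\nu$ then has
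external field bounded by a constant $A_0$ independent of $\nu$. By
\eqref{geodesic} and the definition of $Q_*$,
$$
 \norm\psi^2_{X(D_{j,k})}\ge Q_*-\epsilon(k-j)^2,\qquad \epsilon(l)\to0 .
$$
Since $D_{j,k}$ and $D'_{j,k}$ are causally unrelated, this gives (T2), even on
the original diamond. A curve in $\Omega_\nu\cap E_{j,k}$ splits into arcs in
$D'_{j-l,j}$, $D_{j-l,k+l}$ and $D'_{k,k+l}$. For a large fixed $l$ the outer
arcs are controlled by \eqref{small}, which gives (T1). The sources outside
$\Omega_\nu$ which affect $D_{j,k}$ lie in $D'_{-\nu,j}$, by the Huygens
principle, so their field tends to zero by Lemma \ref{Cut}. Replacing $x_k$ by
$x_{lk}$ gives (T3).
\end{proof}

\begin{lemma}\label{Compact}
There is $L$, depending only on $A$ and $\epsilon(\cdot)$, with the following
property. Given an approximating sequence, replace $x_k^\nu$ by $x^\nu_{Lk}$.
Then in suitable frames, and along a subsequence, the chains converge to the
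chain of a trapped solution $\psi$, and $\psi_\nu\to\psi$ in $X(E_{j,k})$ for
all $j,k$.
\end{lemma}

\begin{proof}
Drop the index $\nu$ from the sets. For $m>l$ put
$\xi_\nu^m=\one_{D_{-m,m}}\psi_\nu$ and
$U_\nu=G(\one_{D_{-2m,m}}\bar\psi_\nu\psi_\nu)$. Then $\norm{\xi^m_\nu}_Y\le C_m$,
and Theorem \ref{Thm2} applies to $U_\nu$. By (T2), Lemma \ref{Cut} and the
Huygens principle,
\begin{equation}\label{approx}
 \D\xi^m_\nu=U_\nu\xi^m_\nu+H_\nu\ \text{ in }E_{-l,l},\qquad
 \limsup_\nu\norm{H_\nu}_{X^*(E_{-l,l})}\le\ep_m,
\end{equation}
where $\ep_m\to0$ for fixed $l$. The term from the boundary of $D_{-m,m}$ is
small because $E_{-l,l}\setminus D_{1-m,m-1}$ is covered, up to a null set, by
$D'_{1-m,-l}$ and $D'_{l,m-1}$.

\emph{Step 1: some weak limit is nonzero.} By (T3), Lemma \ref{Basic}(5), Lemma
\ref{Channel} with vertex $x_0^\nu$, and \eqref{B3},
$$
 1/A\le\norm{\xi_\nu^m}_{X(E_{0,0})}+o(1)
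 \lesssim\ep_m+C_m\beta(\xi_\nu^m)^\delta+o(1).
$$
So for some $l_0$ depending only on $A$ and $\epsilon$, there are frames in which
$\xi_\nu^{l_0}$ has a nonzero weak limit.

\emph{Step 2: if some $\xi^l_\nu$ has a nonzero weak limit, then every sequence
$x_k^\nu$ is bounded.} There is a bounded sequence of points in $D_{-l,l}$. If
the claim fails, then after increasing $l$ and possibly reversing time,
$x_l^\nu\to\infty$. Along a subsequence, $n\cdot x_l^\nu\to+\infty$ locally
uniformly in $\omega$, apart from at most one direction. Let $\eta$ have a
compactly supported profile avoiding this direction. Such waves are dense, and
$\eta$ vanishes in $J^+(x_l^\nu)$ for large $\nu$. Also $J^-(x^\nu_{-l})$ stays
below a fixed time.

Let $\chi_T(t)$ increase from $0$ to $1$ on $[T,T+1]$. Pair \eqref{approx} with
$\chi_T\eta$, and let first $\nu$ and then $T$ tend to infinity. By \eqref{B3}
and \eqref{beta} the term with $U_\nu$ disappears. So the weak limit $\xi^m$
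satisfies $\lim_{t\to\infty}\norm{\xi^m(t)}_{L^2}\le\ep_m$. By \eqref{B4},
$U_\nu$ converges in $L^2_{\rm loc}$, and \eqref{approx} passes to the limit on
the limit $P$ of the future sets $J^-(x^\nu_{-l})^c$. Lemma \ref{Basic}(5) gives
$\norm{\xi^l}_X\le\norm{\xi^m}_{X(P)}\le3\ep_m$. This is false for large $m$.

Step 2 does not use (T3). It shows that two sequences of frames which give
nonzero limits differ by a bounded sequence, since in each of them a long
diamond is bounded and has volume bounded below. Applying this to the frames of
Step 1 centered at different indices, we see that the limit points satisfy
$x_k\ll x_{k+2l_0}$. We take $L=6l_0$.

\emph{Step 3: strong convergence.} Let $\psi$ be the weak limit, restricted to
$\Omega$. By Lemma \ref{DivCurl}, \eqref{B4}, \eqref{approx} and lower
semicontinuity, it satisfies (T1) and (T2). Let $\zeta=S_1(1-S_2)$ be smooth,
compactly supported in $\Omega$, and equal to $1$ near $\overline{D_{-m,m}}$. Put
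$w_\nu=\zeta(\psi_\nu-\psi)$. It tends weakly to zero in bounded sequences of
frames. It also does so in divergent ones, by Step 2 applied to $\psi_\nu$ and to
the constant sequence $\psi$. Thus $\beta(w_\nu)\to0$. Subtract the equations
\eqref{approx} for $\psi_\nu$ and $\psi$, written with smooth cutoffs of this
kind. Up to $O(\ep_m)$, each term contains a factor $w_\nu$, possibly with a
larger $m$. By Lemma \ref{Channel} and \eqref{B3},
$\limsup\norm{w_\nu}_{X(E_{-l,l})}\lesssim\ep_m$. Together with (T2) this proves
the convergence, and (T3) follows.
\end{proof}

From now on the chain of a trapped solution is assumed to have been thinned out
as in Lemma \ref{Compact}. By \emph{frame $k$} we mean a frame in which $x_k=0$
and $x_{k+1}=e_0$. Seen in these frames, the solution runs through a relatively
compact family. We record the consequences, all uniform in $k$.
\begin{itemize}
\item[(C1)] Frames $k$ and $k+l$ differ by a transformation bounded in terms of
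$l$.
\item[(C2)] In frame $k$, mollifications of $\psi$ converge to $\psi$ in
$X(E_{k-l,k+l})$. (Apply the lemma to small translates.) By (T2), $\psi$ can be
approximated there by test functions supported in $\Omega$, with bounded $Y$
norm on $E_{k-l,k+l}$. In particular its $X$ norm on small diamonds is small.
\item[(C3)] The equation $\D\psi=\phi\psi$ holds in the whole of $E_{j,k}$, and
the formula in Lemma \ref{Channel} holds for $\psi$ when $a,b\in\Omega$. (Let
$m\to\infty$ in \eqref{approx}.)
\end{itemize}
For a clock $S$, the set where $S(x_k)<S<S(x_{k+1})$ lies in $E_{k,k+1}$. Hence,
for functions supported in $\Omega$,
\begin{equation}\label{slabs}
 \norm w_X=\sup_k\norm w_{X(E_{k,k+1})},\qquad
 \norm F_{\Gamma^*}=\sup_k\norm F_{\Gamma^*(E_{k,k+1})}.
\end{equation}

\section{Absence of radiation}\label{Radiation}

A trapped solution radiates no charge. If it also has bounded energy, it cannot
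radiate scalar waves for ever. To use this we need a symmetry whose generator is
bounded in all the frames, and some regularity in its direction.

\begin{lemma}\label{Field}
If a trapped solution exists, then there is one, together with a vector field
$Z$, such that $0\le Z(x_k)\le C(x_{k+1}-x_k)$ for all $k$. Here either $Z$ is a
constant nonzero null vector, or $Z(x)=q-x$ for some point $q$.
\end{lemma}

\begin{proof}
Identify vectors with Hermitian $2\times2$ matrices, and put $y=x-x_{-\nu}$. The
map $y\mapsto-y^{-1}$ is conformal and order preserving on $y\gg0$. For
$-\nu<k<\nu$ let $m_k$ be the least number with
$$
 y_k^{-1}-y_\nu^{-1}\le m_k\,(y_k^{-1}-y_{k+1}^{-1}).
$$
It is bounded in terms of the distance from $k$ to either end. Indeed, near
$-\nu$ we have $y_{k+1}\ge(1+\delta)y_k$ by (C1). Near $\nu$ we have
$y_\nu-y_k\le C(y_{k+1}-y_k)$; conjugate by $y_k^{-1/2}$ and use that
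$B\mapsto B(1+B)^{-1}$ is monotone and concave.

Center the image of the solution at $k=0$ if $\max m_k$ stays bounded, and at a
maximizing index otherwise. This gives an approximating sequence, to which we
apply Lemma \ref{Compact}. In the first case the image of $x_\nu$ converges to a
point $q$ as required. In the second case it converges, after division by
$\max m_k$, to a vector $e\ge0$ with $e\le x_{k+1}-x_k$ for all $k$. We have
$e\ne0$ by the minimality of $m_k$. Take a null vector $0\ne Z\le e$.
\end{proof}

Let $\tau_h$ be the action of the flow of $Z$ on $\psi$, $\phi$ and $F$, with
their weights, and let $\cZ$ be its generator. For small $h$ the flow moves $x_k$
within $D_{k-1,k+1}$, so it preserves $\Omega$.

\begin{lemma}\label{Lip}
For the solution in Lemma \ref{Field}, $\cZ\psi\in X$, and
$\norm{\one_{E_{j,k}}\cZ\psi}_Y\le C_{k-j}$.
\end{lemma}

\begin{proof}
Put $\tilde\psi=\tau_h\psi$, $w=\tilde\psi-\psi$, $\mu=\norm w_X$ and
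$\phi'=G(\bar w\tilde\psi+\bar\psi w)$, so that $\D w=\phi w+\phi'\tilde\psi$.
We show that $\mu\lesssim h$.

\emph{Step 1.} Let $D\subset\Omega\cap E_{j,k}$ be a diamond on which $\psi$ and
$\tilde\psi$ have $X$ norm at most $\ep$. By Lemma \ref{Cut} and \eqref{B1},
$\norm{\phi'}_{\Gamma(D)}\lesssim\mu+\ep\norm{\phi'}_{\Gamma(D)}$. By (T2) and
(C2), a curve in $\Omega\cap E_{j,k}$ splits into boundedly many arcs lying in
such diamonds. Hence
\begin{equation}\label{wY}
 \norm{\phi'}_{\Gamma(\Omega\cap E_{j,k})}+\norm{\one_{E_{j,k}}w}_Y
 \le C_{k-j}\,\mu .
\end{equation}
By \eqref{slabs} and Lemma \ref{Channel}, it is now enough to prove, for every
$\ep>0$, that
\begin{equation}\label{goal}
 \Bigl|\int\bar\xi(\phi w+\phi'\tilde\psi)\Bigr|\le\ep\mu+C_\ep h
\end{equation}
for $\xi\in C_c^\infty(E_{k-1,k+2})$ with $\norm\xi_Y\le1$, uniformly in $k$. We
take $k=0$ and work in frame $0$.

\emph{Step 2: the term $\phi'\tilde\psi$.} By (C2) and \eqref{wY} we may replace
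$\tilde\psi$ by a test function supported in $\Omega$. Near its support $\phi'$
is $O(h)$ in $H^{-1}$, and $O(\mu)$ in $H^{1/4}$ by \eqref{B4} and the Huygens
principle. So it is $O(h^\delta\mu^{1-\delta})$ in $L^2$, which suffices.

\emph{Step 3: smoothing the sources of $\phi$.} Choose smooth clocks $S_j$ with
$S_j=0$ on $J^-(x_{j-1})$ and $S_j=1$ off $J^-(x_j)$, and write
$$
 F=S_{-3}F+\sum_{j\le-4}(S_j-S_{j+1})F .
$$
In the first term, (C2) and \eqref{B3} allow us to replace $\psi$ by a test
function. The field of a $C_c^\infty$ source can be approximated in $\Gamma$ by
test functions, and for these Lemma \ref{DivCurl} gives the bound
$Ch^\delta\mu^{1-\delta}$.

In the $j$th term of the sum, insert a cutoff supported in $D_{j-l-1,j+3}$ and
equal to $1$ on $D_{j-l,j+2}$, and then mollify $\psi$ in frame $j$. Call the
result $F_j$. Within any $E_{k,k+1}$, what is cut off lies in
$D'_{k-l/2,k}\cup D'_{k+1,k+l/2}$, and only $O(l)$ of the $F_j$ are nonzero. By
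\eqref{slabs}, (T2) and (C2), the total error is as small as we like in
$\Gamma^*$, and its field is negligible by Lemma \ref{Cut}. So we may replace
$\phi$ by $G\sum_{j\le-4}F_j$, where $F_j$ is bounded in $C_c^1$ in frame $j$.

Suppose $Z=q-x$. Then $q-x_{-i}\ge(1+\delta)^ie_0$, and $w$ is supported in
$J^-(q)$. Use the clocks \eqref{clock} built from $e_0$, with vertex $x_{-1}$,
switching between the two choices of $\theta$ one unit of time below the vertex.
On $J^-(q)$ the function $\theta$ is bounded, while $\vartheta$ is large for
sources in $J^-(x_{-i})$. So these sources are negligible for large $i$. The
finitely many remaining $F_j$ are treated like $S_{-3}F$.

\emph{Step 4: constant $Z$.} Put the origin at $x_{-2}$. In frame $j$, $F_j$ is a
superposition of sources on vertical segments. Join the segments whose indices
are congruent modulo $l+5$. In the notation of Lemma \ref{Cut}, $G\sum F_j$
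becomes a superposition, of bounded total mass, of fields $f(x)/R$, with $f$
supported on the segments. By \eqref{clock} we may insert a cutoff
$\chi(\theta/\vartheta)$, where $\chi\in C_c^\infty(0,\infty)$, with a small
error in $\Gamma$. It remains to treat $V=\chi(\theta/\vartheta)f/R$, where
$\theta$ is built from our null vector $Z$.

Fix $y$ in the support of $V$, with $x$ on the $j$th segment, and compute with
the axes and units of frame $j$. Then $u=e_0$, $Z\lesssim u$ and
$x+\delta u\le0$. The last relation gives
$$
 R\gtrsim1,\qquad Z\cdot u\lesssim|Z\cdot x|,\qquad
 \kappa:=\dot\theta/d\lesssim1 .
$$
Put $p=\partial\theta(y)/d+\kappa\mathsf n$. Then $p\lesssim\partial S$, and
$p^2=2\kappa\varrho/R\ge R^{-2}$ by \eqref{mobius}. Since $Z\cdot\partial\theta$
is constant, $Z\cdot p\lesssim\kappa$. Moreover $u\cdot p\lesssim\kappa+\varrho$.
This is clear for the first choice of $\theta$, and for the second it follows
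from
$$
 |Z\cdot y|\,\partial\theta(y)=|Z\cdot x|\,\partial\theta(x)-2k+dZ .
$$
Every $v\ge0$ satisfies $v\le2(v\cdot p)p/p^2$, and therefore
$$
 \mathsf n\le p/\kappa,\qquad Z/R^2\lesssim\kappa p,\qquad
 u/R^2\lesssim p/\kappa .
$$
Now $\partial V=O(R^{-1})\mathsf n+O(R^{-2})u+O(R^{-1})p$, and
$|\bar\xi\slashed v\slashed Zw|\le\sqrt{2Z\cdot v}\,|\xi|_v|w|_Z$ for $v\ge0$. We
obtain the frame independent inequalities
\begin{equation}\label{pointwise}
 |\bar\xi(\slashed\partial V)\slashed Zw|\lesssim|\xi|_{\partial S}|w|_{\partial S},
 \qquad (|V|+|ZV|)\,|w|_Z\lesssim|w|_{\partial S}
\end{equation}
for arbitrary spinors $\xi$, $w$. Also $V$ is locally bounded and belongs to
$W^{1,1}_{\rm loc}$.

Let $w_0$ be the mean of $\tau_sw$ over $0\le s\le h_0$. Then
$\norm{w_0}_X\lesssim h/h_0$, and $w-w_0=Zw_1$ with
$w_1=Kw:=-\int_0^{h_0}(1-s/h_0)\tau_sw\,ds$. From
$\slashed Z\slashed\partial+\slashed\partial\slashed Z=2Z$,
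$$
 2\int V\bar\xi\,Zw_1=\int\overline{K^*(V\slashed Z\xi)}\,\slashed\partial w
 -\int\overline{\slashed\partial\xi}\,V\slashed Zw_1
 -\int\bar\xi(\slashed\partial V)\slashed Zw_1 .
$$
The last term is $O(h_0\mu)$ by \eqref{pointwise}. For the others, integrate by
parts along $Z$ in the definition of $X$ to get
$$
 \norm{\slashed Z\zeta}_X^2\le4\,\norm{\,|\zeta|_Z}_{L^2}\norm{\,|Z\zeta|_Z}_{L^2}.
$$
With \eqref{pointwise} this gives $\norm{K^*(V\slashed Z\xi)}_X\lesssim h_0^{1/2}$
and $\norm{V\slashed Zw_1}_X\lesssim h_0^{1/2}\mu$. By \eqref{wY},
$|\int V\bar\xi w|\lesssim h_0^{1/2}\mu+h/h_0$, and \eqref{goal} follows.
\end{proof}

\begin{lemma}\label{NoRad}
If a trapped solution exists, then there is one for which
$$
 \Rad F(s,\omega)=c(\omega)\quad\text{for }s<\sup_kn\cdot x_k,
$$
with $c$ independent of $s$.
\end{lemma}

Here $\Rad F$ is a distribution. It is well defined because
$\int\varphi(n\cdot x,\omega)\,d\omega$ belongs to $\Gamma$ for every test
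function $\varphi$.

\begin{proof}
Take the solution of Lemma \ref{Field}, and let $|Z|_k$ be the size of the
coefficients of $Z$ in frame $k$. In that frame let $\chi_k$ be a smooth average
of $\one_{t>0}$ over changes of frame close to the identity. It is a clock whose
gradient is supported in $E_{k-1,k+1}$, and $Z\chi_k$ is a signed average of
clocks with mass $O(|Z|_k)$. Put $F_{jk}=(\chi_j-\chi_k)F$. We have
\begin{equation}\label{energy}
 \frac1{16\pi^2}\iint(n\cdot Z)\,|\partial_s\Rad F_{jk}|^2\,ds\,d\omega
 \le\int F_{jk}\,\cZ GF_{jk},
\end{equation}
where $n\cdot Z=n\cdot q-s$ if $Z=q-x$. For a source in $C_c^\infty(\Omega)$ this
is an identity, since the symmetric part of $\cZ G$ is $\cZ(G-G^*)/2$, and the
weight is nonnegative on the support of the integrand. In general, first mollify
along the flow of $Z$, then approximate by (C2), and use Lemma \ref{Lip},
\eqref{B1} and Fatou's lemma.

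By \eqref{div}, $\partial_\mu(\bar\psi\gamma^\mu\cZ\psi)=iF\,\cZ\phi$. Hence the
right hand side of \eqref{energy} equals
\begin{equation}\label{ends}
 i\int\bar\psi\,\slashed\partial(\chi_j-\chi_k)\,\cZ\psi
 -\int F_{jk}\,\cZ G\bigl((1-\chi_j)F\bigr)-\int F_{jk}\,\cZ G(\chi_kF).
\end{equation}
All three terms are bounded uniformly in $j$ and $k$. For the first use Lemma
\ref{Lip}. In the second, use Lemma \ref{Cut} for the sources in $J^-(x_{j-1})$,
and \eqref{B1} for the others, which lie in $E_{j-1,j+1}$. The third involves
only $E_{k-1,k+1}$.

Suppose that $|Z|_k\to0$ as $k\to\pm\infty$. Then \eqref{ends} tends to zero as
$j\to-\infty$ and $k\to\infty$. Indeed, the part of the second integral over
$J^+(x_{j+l})$ is small for large $l$, since it only sees sources in
$D'_{j+1,j+l}$. In all that remains, (C2) allows us to replace the
undifferentiated factors $\psi$ outside $G$ by test functions in frame $j$ or
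$k$. In these frames $\cZ\psi\to0$ weakly, and the two potentials tend to zero
in $L^2_{\rm loc}$ by \eqref{B4}. So \eqref{energy} gives the conclusion.

Otherwise $|Z|_{k_\nu}\ge\delta$ along a divergent sequence. The measure
$(n\cdot Z)|\partial_s\Rad F|^2ds\,d\omega$ is finite and independent of the
frame. So its mass on $\{n\cdot x_{k_\nu-l}<s<n\cdot x_{k_\nu+l}\}$ tends to
zero. A limit of the solution in the frames $k_\nu$ therefore has
$\partial_s\Rad F=0$ for $\inf_kn\cdot x_k<s<\sup_kn\cdot x_k$. It still carries
a field $Z\ne0$ as in Lemma \ref{Field}, so the infimum is $-\infty$ for all
directions but at most one.
\end{proof}

\section{Regularity outside the light cone}\label{Exterior}

Fix the solution of Lemma \ref{NoRad}. By a \emph{vertex} we mean a point within
a small fixed distance of the segment $[x_k,x_{k+1}]$ in frame $k$. Put
$\phi_c=\Phi[c\one_{s<0}]$. This is a free wave, homogeneous of degree $-1$.

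\begin{theorem}\label{Thm3}
Translate a vertex to the origin in its frame $k$. Then $\psi$ and $\phi$ are
smooth in $E=E(0)$, the function $c$ is smooth, and
\begin{equation}\label{symbol}
 r^{3/2+|\alpha|}|\partial^\alpha\psi|
 +r^{1+|\alpha|}|\partial^\alpha(\phi-\phi_c)|
\end{equation}
is bounded in $E$ and tends to zero as $r\to\infty$, for every $\alpha$. All this
holds uniformly in the vertex and in $k$.
\end{theorem}

In this section $\psi$, $\phi$ and $F$ are restricted to $E$. Put $f=\Rad F$.
The sources in $J^-(0)$ have Radon transform $\one_{s<0}(c-f)$. By \eqref{B2}
this is continuous at $s=0$, since the sources in $J^-(x_{k-1})$ do not
contribute there. Hence $c=f(0)$. With (C3) we obtain a closed system in $E$:
\begin{equation}\label{closed}
 \psi=\mathcal G(\phi\psi),\qquad \phi=\mathcal W(\bar\psi\psi),\qquad
 \mathcal WF:=GF+\Phi[f_-],
\end{equation}
where $f_-=\one_{s<0}(f(0)-f)$. We know that $\psi\in Y$, and $\phi\in\Gamma$ by
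Lemma \ref{Cut} and \eqref{B1}.

The system \eqref{closed} is invariant under rotations and dilations. Let
$P_{\le N}$ be a smooth projection onto frequencies $\lesssim N$ for this group,
and $P_{>N}=1-P_{\le N}$. These operators are averages over the group with
bounded mass. So they are bounded in all our norms, and they obey the usual
support rules for products. We use the coordinates
$$
 t=e^\rho\sinh\sigma,\quad r=e^\rho\cosh\sigma,\qquad u=t-r,\quad v=t+r .
$$

\begin{lemma}\label{Smoothing}
Let $\psi_1,\psi_2,\xi$ be supported in $E$ and have $Y$ norm at most $1$, and
let $V=\one_E\mathcal W(\bar\psi_1\psi_2)$. Then for $K,N\ge2$,
\begin{gather}
 \norm{V\xi}_{Y^*}\lesssim1,\label{S1}\\
 \norm{(P_{>N}V)P_{\le K}\xi}_{X^*}
 +\norm{P_{>N}((P_{\le K}V)\xi)}_{Y^*}\lesssim K^CN^{-\delta},\label{S2}\\
 \norm{P_{\le N}V}_\Gamma\lesssim\log^2N.\label{S3}
\end{gather}
\end{lemma}

\begin{proof}
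We have $\norm{f_-}_{\dot B^{1/2}_{2,\infty}}\lesssim\norm f_{\dot B^{1/2}_{2,1}}$,
as one sees by taking differences. So \eqref{S1} follows from \eqref{B1} and two
applications of \eqref{B2}. It also follows that $V$, rescaled from $r\approx R$
to $r\approx1$, is bounded in $H^{1/4}$ uniformly in $R$.

Let $Q_{jm}$ be the cell $|\rho-j|,|\sigma-m|\le1$, with measure
$d\rho\,d\sigma\,d\omega$. It is a layer of relative thickness $e^{-2|m|}$, so
the last bound gives
\begin{equation}\label{cells}
 \norm{e^\rho V}_{L^2(Q_{jm})}\lesssim e^{-\delta|m|},\qquad
 \norm{e^\rho P_{>N}V}_{L^2(Q_{jm})}\lesssim e^{-\delta|m|}N^{-\delta}.
\end{equation}
The flux density through the level sets of $\sigma$ is
$|\xi|_*^2=e^{2\rho}r^2|\xi|^2_{\partial\sigma}$, and \eqref{CS} gives
$|V\bar\xi_1\xi_2|\,dx\le|e^\rho V||\xi_1|_*|\xi_2|_*\,d\rho\,d\sigma\,d\omega$.
For fixed $m$, distant cells are causally unrelated. Hence the $X$ norms of a
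spinor on these cells are square summable in $j$, and the same is true of $X^*$
norms by duality. The first half of \eqref{S2} now follows from \eqref{cells}
and Bernstein's inequality for $P_{\le K}\xi$ in $(\rho,\omega)$.

For the second half, apply Bernstein's inequality to $P_{\le K}V$. The cells with
$|m|>B$ contribute $O(K^Ce^{-\delta B})$. With the same error we may mollify
$P_{\le K}V$ in $\sigma$ at scale $e^{-CB}$, by the $H^{1/4}$ bound. On each
remaining cell, rescaled to unit size, we apply Lemma \ref{DivCurl}; the
operator $P_{>N}$, moved to the test function, gains $N^{-1}$ in $H^{-1}$. These
cells contribute $O(K^Ce^{CB}N^{-\delta})$. Take $B$ to be a small multiple of
$\log N$.

To prove \eqref{S3}, replace $f$ by $P_{\le N}f$. By Theorem \ref{Thm2},
$$
 \norm{\Phi[f]}_\Gamma+\sup_s\norm{f(s)}_{L^2(S^2)}\lesssim1,\qquad
 |(s\partial_s)^i\nabla_\omega^jf|\lesssim N^{C_{ij}} .
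$$
We must integrate $|\Phi[f_-]|$ over a curve $\mathcal C\subset E$. After
extending and rescaling it, we may assume that it crosses $t=0$ at $r=1$. If
$h(s,\omega)$ is a Schwartz function with polynomial bounds in $N$, an
integration by parts on the sphere gives
$|\Phi[h]|\lesssim N^C\langle r\rangle^{-1}\langle r-|t|\rangle^{-1}$ in $E$.
Since $d\tau\le\sqrt{du\,dv}$,
\begin{equation}\label{scales}
 \int_{\mathcal C}|\Phi[h(2^j\cdot)]|\,d\tau\lesssim N^C2^{-|j|/2}.
\end{equation}
So in each of the dyadic sums below only $O(\log N)$ terms matter.

Split $f=f^1+f^0$ into Mellin frequencies $|k|\ge1$ and $|k|\le2$, with respect
to $|s|^{ik}$. Then $f^1(0)=0$. Let $\mathcal H$ be the Hilbert transform in $s$.
On even and odd functions, multiplication by $\sgn s$ equals
$i\coth(\pi k/2)\mathcal H$ and $i\tanh(\pi k/2)\mathcal H$, respectively. On
$1\le|k|\lesssim N$ these multipliers are averages of dilations with mass
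$O(\log N)$. Each Littlewood-Paley piece of $\mathcal H$ is an average of time
translations, and $s\mapsto-s$ corresponds to $x\mapsto-x$. All these maps
preserve $\Gamma$, so by \eqref{scales} the contribution of $f^1$ is
$O(\log^2N)$.

Decompose $f^0_-$ dyadically in $s$. After rescaling, a piece $h$ is supported in
$I=[-2,-1/2]$, and $\norm{\partial_sh}_{L^2}\lesssim1$. If $\dot x$ is the unit
tangent of a curve in $E$, then
$$
 |\Phi[h]|^2\lesssim\int|\partial_sh(n\cdot x,\omega)|^2(n\cdot\dot x)\,d\omega
 \cdot\int\frac{\one_I(n\cdot x)}{n\cdot\dot x}\,d\omega .
$$
The first factor has integral $O(1)$ along the curve. Computing in the rest frame
of $\dot x$, we bound the second by
$2\pi\int_I(-(x-se_0)^2)_+^{-1/2}ds\lesssim(\langle u\rangle\langle v\rangle)^{-1/2}$.
Its integral over the part $r\le N^C$ of the curve is $O(\log N)$, and the rest
of the curve is handled by the pointwise bound. So each piece contributes
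$O(\log^{1/2}N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $a(N)$ and $y(N)$ be the suprema over $N'\ge N$ of the $X$ and $Y$ norms of
$P_{>N'}\psi$. By (C2), $a(N)\to0$ uniformly. By the support rules, Lemma
\ref{Smoothing} applies to $P_{>K}\phi$ with an extra factor $y(K/C)$. Split
$$
 \phi\psi=\phi\,P_{\le K}\psi+P_{\le K}\phi\,P_{>K}\psi+P_{>K}\phi\,P_{>K}\psi .
$$
For $N$ a large power of $K$, \eqref{closed}, \eqref{S1} and \eqref{S2} give
$$
 y(N)\lesssim a(K)+K^{-1},\qquad a(N)\lesssim y(K/C)^2+K^{-1}.
$$
Iterating, $y(N)\lesssim\exp(-\log^\delta N)$. In particular
$$
 y^*(N)=\sup_{N'\ge N}(\log N'/\log N)^4\,y(N')
$$
is finite, and \eqref{S3} gives
$\norm{P_{>N}\phi}_\Gamma\lesssim y^*(N/C)\log^3N$. Now let $K$ be a small power
of $N$, and write
$$
 P_{>N}(\phi\psi)=P_{>N}(\phi\,P_{>N/C}\psi)
 +P_{>N}(P_{>N/C}\phi\,P_{\le N/C}\psi).
$$
Splitting $\psi$ at $K$, we bound the second term in $X^*$ by
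$(y(K)\log^3N+K^CN^{-\delta})\,y^*(N/C)$. The first term is $O(a(N/C))$ in $X^*$.
Splitting $\phi$ at $K$, we bound it in $Y^*$ by
$(y(K/C)+K^CN^{-\delta})\,y(N/C)$. Thus $a(N)\le o(1)y^*(N/C)$, and then
$y^*(N)\le o(1)y^*(N/C)$. So $y$ decays faster than any power. All derivatives of
$\psi$ with respect to rotations and dilations therefore belong to $Y$.

The following pointwise bounds hold together with all such derivatives. Let
$\psi_\pm=\frac12(1\pm\gamma^0\gamma^j\omega_j)\psi$, where
$\omega=\mathbf x/r$. Then $|\psi|_*^2=r^2(|u||\psi_+|^2+v|\psi_-|^2)$, and by
Sobolev's inequality $\sup_\omega|\psi|_*$ is bounded in
$L^2_\rho\cap L^\infty_\rho$, uniformly in $\sigma$. Hence
$\iint r\sup_\omega|F|\,du\,dv\lesssim1$, which shows that $r\,GF$ is bounded.
So is $r\Phi[f_-]$, by an integration by parts on the sphere. The Dirac equation
expresses $r\partial_v(r\psi_+)$ and $r\partial_u(r\psi_-)$ through $r\psi_-$ and
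$r\psi_+$, respectively, and their angular derivatives, with coefficients $1$
and $r\phi$. Integrating from null infinity, where $r\psi$ vanishes, we get
$\psi=O(r^{-3/2})$.

Next, $\square\psi=(i\slashed\partial\phi-\phi^2)\psi$, and for $w=\phi$ or
$w=\psi$,
$$
 4\partial_u\partial_v(rw)=r^{-2}\Delta_\omega(rw)+r\square w .
$$
By Lemmas \ref{Channel} and \ref{NoRad}, $\partial_u(rw)\to0$ as $v\to\infty$ and
$\partial_v(rw)\to0$ as $u\to-\infty$, in the sense of distributions. So we may
integrate this equation from infinity in either variable. By induction, treating
$\phi$ before $\psi$ at each order, every derivative $\partial_u$ or
$\partial_v$ gains a factor $r^{-1}$. Since $c=f(0)$ is smooth, \eqref{symbol} is
bounded.

For a test function $\varphi$ supported in $E\cap\{r\approx1\}$, formula
\eqref{closed} gives
\begin{equation}\label{blowdown}
 \Bigl|\int\varphi(x)\,R\,(\phi-\phi_c)(Rx)\,dx\Bigr|
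 \lesssim\norm\varphi_{C^1}\int_E\frac{|F|}{R+r}\,dx .
\end{equation}
The right hand side is $O(R^{-1/2}+\norm\psi^2_{X(E\cap\{r>\sqrt R\})})$, and this
tends to zero by (C2). Interpolation with the bounds just proved shows that
\eqref{symbol} tends to zero.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{Final}

Suppose the theorem is false. We have obtained a chain and a solution of
\eqref{massless} which is smooth on the union of the sets $E(a)$, with $a$ a
vertex, and satisfies Theorem \ref{Thm3}. Moreover $\psi$ does not vanish
identically on any $E(x_k)$. Only these properties are used below, and they
persist in limits taken in the frames $k$.

Let $\lambda_k$ be the proper length of $x_{k+1}-x_k$, and $b_k$ its Lorentz
factor in frame $0$. We may assume that
\begin{equation}\label{lambda}
 \lambda_k\le C\quad\text{for }k\le0 .
\end{equation}
Indeed, if this fails, take a limit at indices $k\to-\infty$ where $\lambda_k$
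exceeds all of $\lambda_{k+1},\dots,\lambda_0$, and reverse time. From now on
$x_0=0$, $E=E(0)$, and the chain means the polygon through the points $x_k$.

\subsection{Carleman estimates}

For a real constant $c_0$ let $U_0=i\slashed\partial(c_0/r)-c_0^2/r^2$. Then
$$
 e^{2\rho}r(\square-U_0)w=(L-\partial_\rho^2)(rw),\qquad
 L=\partial_\sigma^2+\sech^2\sigma\,\Lambda,
$$
where $\Lambda=-\Delta_\omega+c_0^2+ic_0\gamma^j\omega_j$ is a bounded
self-adjoint perturbation of $-\Delta_\omega$. If $\nu(\nu+1)$ is a positive
eigenvalue of $\Lambda$, the corresponding positive eigenvalues of $L$ are
$(\nu-j)^2$, with $j$ an integer and $0\le j<\nu$. The numbers $\nu$ approach the
integers. Hence the set $\Sigma_1$ of those $a>-1/2$ for which $(a+1/2)^2$ is in
the spectrum of $L$ is closed and countable, and modulo $1$ it accumulates only
at $1/2$. If $c_0=0$, then $\Sigma_1=\{1/2,3/2,\dots\}$. Put
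$\Sigma=\Sigma_1\cup\{0,1,2,\dots\}$.

Norms without subscript are now in $L^2(d\rho\,d\sigma\,d\omega)$. Put
$$
 \nabla W=(W,\partial_\rho W,\partial_\sigma W,\sech\sigma\,\nabla_\omega W),\qquad
 \norm W_{\mathcal E}=\norm{\nabla W}
 +\norm{\langle\nabla_\omega\rangle^{1/2}\langle\partial_\rho\rangle^{1/2}W}.
$$

\begin{lemma}\label{Carleman}
Let $W$ be smooth, compactly supported in $\rho$, and square integrable together
with its derivatives. If $a>-1/2$ and $a\notin\Sigma_1$, then
\begin{equation}\label{Car1}
 (1+a)\norm{e^{(a+1/2)\rho}W}+\norm{e^{(a+1/2)\rho}\partial_\rho W}
 \lesssim\norm{e^{(a+1/2)\rho}(L-\partial_\rho^2)W}.
\end{equation}
If $c_0=0$, $a>0$ is not an integer, and $(L-\partial_\rho^2)W=H_1+H_2$, then
\begin{multline}\label{Car2}
 \norm{e^{a\rho}\nabla W}+\norm{e^{a\rho}W}_{\mathcal E}
 \lesssim(1+a)\norm{e^{a\rho}\cosh\sigma\,H_1}+\norm{e^{a\rho}H_2}\\
 +\norm{\langle\nabla_\omega\rangle^{1/2}\langle\partial_\rho\rangle^{-1/2}
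 e^{a\rho}H_2}.
\end{multline}
The constants depend only on the distance from $a$ to the excluded values.
\end{lemma}

\begin{proof}
Take the Fourier transform in $\rho$, with dual variable $k$. Then \eqref{Car1}
follows from the spectral theorem. For \eqref{Car2} expand also in spherical
harmonics. With $z=k+ia$ and $\zeta=1+|z|$ we must consider
$$
 W''+\bigl(\ell(\ell+1)\sech^2\sigma+z^2\bigr)W=H,\qquad\text{where}\qquad
 \norm W\lesssim\frac{\norm H}{(1+a)(1+|k|)}
$$
by the spectral theorem. This suffices if $\ell\lesssim\zeta$. Otherwise let $I$
be the interval on which $\ell\sech\sigma\ge2\zeta$, and put
$$
 p^2=\ell(\ell+1)\sech^2\sigma+\operatorname{Re}z^2,\qquad
 J=p^{1/2}|W|+p^{-1/2}|W'| .
$$
Since $|p'|+|p''|\lesssim p$ and $\int_Ip^{-1}\lesssim\zeta^{-1}$, the
Liouville-Green approximation gives
$\sup_IJ\lesssim\inf_IJ+\int_Ip^{-1/2}(|H|+a|k||W|)$. Estimating the infimum on a
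unit interval at the end of $I$, we get
\begin{equation}\label{WKB}
 \sup_IJ\lesssim(\zeta+a|k|)\zeta^{-1/2}\norm W
 +\min\bigl(\zeta^{-1/2}\norm H,\ \ell^{-1/2}\norm{\cosh\sigma\,H}\bigr).
\end{equation}
Thus $\sup J\lesssim\zeta^{-1/2}\norm H$, and
$\norm{\sech\sigma\,W}\lesssim(\ell\zeta)^{-1/2}\norm H$. By duality,
$\norm W\lesssim(\ell\zeta)^{-1/2}\norm{\cosh\sigma\,H}$. Inserting this in
\eqref{WKB} gives
$\ell\norm{\sech\sigma\,W}\lesssim(1+a)\norm{\cosh\sigma\,H}$. Finally, $W'$ is
estimated by pairing the equation with $W$.
\end{proof}

We apply this to pairs $w=(\psi',\phi')$ of three kinds: $(\psi,0)$, a derivative
$\partial_e(\psi,\phi)$ with $e\in\R^{1+3}$, and the difference between
$(\psi,\phi)$ and a translate. Put $W_1=e^{\rho/2}r\psi'$ and $W_0=r\phi'$. With
a smooth partition of unity $\chi_j=\chi(\rho-j)$, let
$$
 \norm w_j=\norm{\chi_jW_1}+\norm{\partial_\rho(\chi_jW_1)}
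 +\norm{\chi_jW_0}_{\mathcal E}.
$$
The \emph{order} of $w$ is the supremum of those $a$ for which $e^{aj}\norm w_j$
is bounded as $j\to\infty$. By Theorem \ref{Thm3} it is at least $0$ for the
first kind, and at least $1$ for the others. If $a$ is less than the order, then
\begin{equation}\label{decay}
 r^{3/2+|\alpha|}|\partial^\alpha\psi'|+r^{1+|\alpha|}|\partial^\alpha\phi'|
 \lesssim r^{-a}\qquad(r\ge1)
\end{equation}
in $E$. This follows by interpolation with the symbol bounds where
$r-|t|\ge r^{1-\ep}$, and by Taylor's formula in the rest of $E$. Taylor's formula
also shows that the order does not depend on the vertex.

If $(\psi,0)$ had infinite order, then \eqref{Car1} with $c_0=0$ and
$a\to\infty$, together with $|\square\psi|\lesssim r^{-2}|\psi|$, would give
$\psi=0$ in $E$. So its order $a_*$ is finite. It follows that
\begin{equation}\label{escape}
 |x_k|\to\infty\quad\text{as }k\to-\infty .
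\end{equation}
For otherwise $\psi$, which is supported in $\Omega$, would vanish for
$r>|t|+C$, and would have infinite order by Taylor's formula.

\subsection{The Coulomb field}

Suppose $c\ne0$. It transforms as a function of degree $-1$ on the null cone, so
its $L^2$ norm does not depend on the frame. Since it is also bounded in every
frame $k$, the factors $b_k$ are bounded. Thus a limit $e$ of $x_k/|x_k|$, as
$k\to-\infty$, is timelike. Apply Theorem \ref{Thm3} at the vertices $0$ and
$x_k$, and use \eqref{lambda} and \eqref{escape}. For $y\in E\cap E(e)$ we find
that $|x_k|\phi(|x_k|y)$ tends both to $\phi_c(y)$ and to $\phi_c(y-e)$. By
homogeneity $\partial_e\phi_c=0$. In the rest frame of $e$, which we now adopt,
$\phi_c=c_0/r$. If $c=0$ we put $c_0=0$.

Given $\ep>0$, each of our pairs $w$ satisfies
\begin{equation}\label{ineq}
\begin{aligned}
 |(\square-U_0)\psi'|&\le\ep\,(r^{-2}|\psi'|+r^{-3/2}|\partial\phi'|
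 +r^{-5/2}|\phi'|),\\
 |\square\phi'|&\le\ep\,r^{-3/2}|\psi'|
\end{aligned}
\end{equation}
for $\rho\ge j_1-1$, if $j_1$ is large. Note that
$|\partial\phi'|\lesssim e^{-2\rho}|\nabla W_0|$. Apply Lemma \ref{Carleman} to
$w\sum_{j_1<j<j_2}\chi_j$, putting the cutoff terms in $H_2$. For $a>0$ outside
$\Sigma$ and $\ep\le\ep(a)$, we obtain
\begin{equation}\label{three}
 \sum_{j_1\le j\le j_2}e^{2aj}\norm w_j^2
 \le C_a\sum_{j\in\{j_1,j_1+1,j_2-1,j_2\}}e^{2aj}\norm w_j^2 .
\end{equation}
For $w=(\psi,0)$ this holds for all $a>-1/2$ outside $\Sigma_1$. We draw three
conclusions.

\begin{itemize}
\item[(O1)] If $a$ is below the order, we may let $j_2\to\infty$. Then
$\norm w_j\lesssim e^{-a(j-j_1)}(\norm w_{j_1}+\norm w_{j_1+1})$. Moreover the
tails of the series decay geometrically, so a finite order is an excluded value.
\item[(O2)] If $a$ is above the order, the series diverges. Then
$\norm w_j\gtrsim e^{-aj}$ for at least one of any two consecutive large $j$. It
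is enough that one partial sum be large, so this is uniform on compact families.
Interpolating with \eqref{decay}, we get the same lower bound for the $L^2$ norm
of $(W_0,W_1)$ over $|\rho-j|\le1$, $|\sigma|\le\ep j$, for any fixed $\ep>0$.
\item[(O3)] If $w=\partial_e(\psi,\phi)$ has infinite order, then $w=0$ in $E$.
\end{itemize}

To prove (O3), let $a\to\infty$ at a fixed distance from $\Sigma$. The factors
$1+a$ in \eqref{Car1} and \eqref{Car2} cancel, so one $\ep$ in \eqref{ineq} works
for all $a$, and $w=0$ for large $\rho$. The same holds at the vertices
$x_{\pm1}$. Hence $w$ vanishes for large $r$ in a fixed neighborhood of $E$.
Choose $T$ large and then $\ep$ small. In the region $r^2\ge(1-\ep)t^2$,
$|t|\le T$, the function $w$ vanishes near $|t|=T$ and for large $r$. The
hyperboloids $r^2-(1-\ep)t^2=\text{const}>0$ are strongly pseudoconvex, and $w$
solves a system with principal part $\square$. By H\"ormander's theorem
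\cite[Theorem 28.3.4]{Ho}, whose Carleman estimate applies componentwise, the
vanishing propagates inwards across all of them. This proves (O3).

\subsection{The boosts}

We claim that
\begin{equation}\label{boost}
 b_k\le|x_k|^{o(1)}\quad\text{as }k\to-\infty .
\end{equation}
This is known if $c\ne0$, so let $c=0$. By (O1), $a_*\ge1/2$, and \eqref{decay}
holds for $(\psi,0)$ uniformly at all vertices. Then \eqref{blowdown} shows that
\eqref{symbol} is $O(r^{-\delta})$, again uniformly.

Let $R=(|x_k|+b_k)^3$. By (O2) and \eqref{decay}, there is a ball of radius
$R^{1-C\ep}$ in $E\cap E(x_k)$ on which $|\psi|\ge R^{-3/2-a_*-C\ep}$. In frame
$k$, some point of this ball has $r\gtrsim b_kR^{1-C\ep}/\lambda_k$. Applying
\eqref{decay} at that point,
$$
 R^{-3/2-a_*-C\ep}\lesssim b_k^{1/2}\lambda_k^{-3/2}
 \bigl(b_kR^{1-C\ep}/\lambda_k\bigr)^{-3/2-a_*+\ep}.
$$
By \eqref{lambda} this gives $b_k\lesssim R^{C\ep}$, which is \eqref{boost}.

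Now let $z\le0$ be a large vector at distance $d$ from the chain. By
\eqref{boost}, there are points $x^-\le z\le x^+\le0$ of the chain within
$(1+d)|z|^{o(1)}$ of $z$. Any point of $E(z)$ not on the chain lies in $E(x)$ for
some $x$ on the chain between them. Hence the translate $(\psi,\phi)(\cdot+z)$
satisfies the symbol bounds with constants $|z|^{o(1)}$ on
$E\cap\{r\ge(1+d)|z|^{o(1)}\}$. Its difference $w$ from $(\psi,\phi)$ satisfies
\eqref{ineq} on a set of the same form. Applying this to the points of the
segment from $0$ to $z$, we also see that $r\phi'$ and its derivatives in
$(\rho,\sigma,\omega)$ are $O(|z|^C/r)$. This controls the integration in
$\sigma$, and we conclude:
\begin{equation}\label{translate}
 \text{if }d\le|z|^{o(1)},\text{ one can take }\
 e^{j_1}+\norm w_{j_1}+\norm w_{j_1+1}\le|z|^{o(1)} .
\end{equation}

\subsection{The solution is static}

Suppose that $\partial_e(\psi,\phi)$ has finite order for every $e\ne0$. Then
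there are subspaces
$\R^{1+3}=\mathcal V_0\supsetneq\dots\supsetneq\mathcal V_p=\{0\}$ and numbers
$a_0<\dots<a_{p-1}<a_p=\infty$ such that the order is $a_i$ on
$\mathcal V_i\setminus\mathcal V_{i+1}$. We prove by induction on $i$ that
$$
 \dist(x_k,\mathcal V_i)\le|x_k|^{o(1)}\quad\text{as }k\to-\infty .
$$
For $i=p$ this contradicts \eqref{escape}.

Assume the bound for some $i<p$. Let $z$ be the orthogonal projection of $x_k$ on
$\mathcal V_i$, and let $z'$ be the component of $z$ orthogonal to
$\mathcal V_{i+1}$. By \eqref{boost}, $z\le0$ for large $|k|$. The difference
$w=(\psi,\phi)(\cdot+z)-(\psi,\phi)$ is an integral of translates of
$\partial_z(\psi,\phi)$, so its order is at least $a_i$. By (O1) and
\eqref{translate},
$$
 \norm w_j\le|z|^{o(1)}R^{-a_i+\ep},\qquad R=e^j .
$$
Take $R\approx|z|^B$ with $B$ large and fixed, choosing $j$ as in (O2) for the
direction of $z'$. On $|\rho-j|\le1$, $|\sigma|\le\ep j$, Taylor's formula and
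\eqref{decay} show that $w$ equals $\partial_{z'}(\psi,\phi)$ up to terms of size
$|z|^2R^{-a_i-1+\ep}$ and $|z|R^{-a_{i+1}+\ep}$. By (O2),
$$
 |z'|R^{-a_i-\ep}\lesssim|z|^{o(1)}R^{-a_i+\ep}+|z|^2R^{-a_i-1+\ep}
 +|z|R^{-a_{i+1}+\ep}.
$$
For $B$ large, independently of $\ep$, this gives
$|z'|\lesssim|z|^{2B\ep+o(1)}$. The induction is complete.

By (O3), therefore, $\partial_e(\psi,\phi)=0$ in $E$ for some $e\ne0$. If $e$ is
not timelike, every point of $E$ is the end of a half-line in $E$ parallel to
$e$, and the decay of $\psi$ forces $\psi=0$ in $E$. So $e$ is timelike. In its
rest frame we have a smooth, time independent solution of \eqref{massless} on
$\R^3$, with $|\psi|+r|\nabla\psi|=o(r^{-3/2})$ and
$|\phi|+r|\nabla\phi|=O(r^{-1})$. Since
$$
 (\D-\phi)(\mathbf x\cdot\nabla\psi)=(\phi+\mathbf x\cdot\nabla\phi)\psi,
$$
identity \eqref{div} and the equation $-\Delta\phi=\bar\psi\psi$ give
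$$
 0=\int_{\R^3}(\phi+\mathbf x\cdot\nabla\phi)\,\bar\psi\psi
 =\frac12\int_{\R^3}|\nabla\phi|^2 .
$$
Thus $\phi=0$. Then $\psi$ is harmonic and decays, so $\psi=0$ in $E$. This
contradiction proves Theorem \ref{Thm1}. \qed

\section{Proof of \eqref{B2}--\eqref{beta}}\label{Fourier}

We decompose free waves according to the size $\mu$ of the frequency of the
profile in $s$, and according to the direction $\omega$. For a cap $\kappa$ of
radius $\theta$, let $g_{\mu,\kappa}$ be a boost along the center of $\kappa$,
composed with a dilation, which takes waves of frequency $\mu$ and direction in
$\kappa$ to frequency $\approx1$ and a cap of radius $\approx1$. Every $g$ is of
this form up to a bounded factor. We write $\beta_{\mu,\kappa}$ for the
corresponding $\beta_g$.

A clock is bounded and has locally bounded variation, uniformly in the frame. So
multiplication by it maps $H^1_{\rm loc}$ to $H^\delta_{\rm loc}$. Duality and
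interpolation give the first half of \eqref{beta}.

Let $\norm\eta_2=1$, and let $\eta^K$ be the part of $\eta$ with frequency between
$\mu/K$ and $K\mu$ and direction within $K\theta$ of $\kappa$. In the frame
$g_{\mu,\kappa}$, the spatial frequencies of $\eta-\eta^K$ either exceed
$K^\delta$, or lie in a set of measure $O(K^{-\delta})$. Hence
$\beta_{\mu,\kappa}(\eta)\lesssim\norm{\eta^K}_2+K^{-\delta}$. In particular
$\beta_g(\eta)\to0$ as $g\to\infty$. With the local decay of $\eta$, this gives
the second half of \eqref{beta}. Also, for fixed $\mu$ and $\theta$, at most
$K^C$ caps have $\beta_{\mu,\kappa}(\one_P\eta)\ge K^{-1}$. By Lemma \ref{Atoms}
there is $q<\infty$ such that
\begin{equation}\label{count}
 \norm{\beta_{\mu,\kappa}(\xi)}_{\ell^q_\kappa}\lesssim\norm\xi_Y,\qquad
 \beta_{\mu,\kappa}(\one_P\eta)\lesssim\min(\mu/\mu',\mu'/\mu)^\delta,
\end{equation}
the second inequality for $\eta$ of frequency $\mu'$.

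We use the following case of \cite[Theorem 1.1]{Ta}, which extends \cite{Wo}.

\begin{theorem}\label{Wolff}
Let $u_1,u_2$ be free half-waves on $\R^{1+3}$ of frequencies $\approx1$ and
$\approx N\ge1$, travelling in directions which lie in two fixed small separated
caps. For $3/2\le p\le2$,
$$
 \norm{u_1u_2}_{L^p}\lesssim N^C\norm{u_1(0)}_{L^2}\norm{u_2(0)}_{L^2}.
$$
For $p=2$ the factor $N^C$ may be omitted.
\end{theorem}

Interpolating with the trivial $L^\infty$ bound, we may for some $p<2$ replace
the norms on the right by the $L^p_\omega L^2_s$ norms of the profiles. We need
one more lemma.

\begin{lemma}\label{Modulation}
Let $B$ have Fourier support within $O(1)$ of the light cone and within $O(N)$ of
the origin. Then
$|\int B\,\bar\eta\xi|\lesssim N^{1-\delta}\norm B_{L^2}\norm\eta_2\norm\xi_Y$.
\end{lemma}

\begin{proof}
Normalize the three norms to $1$. By Lemma \ref{Basic}(4), $\xi$ lies in the
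space $V^2$ of \cite{HHK} adapted to the Dirac flow. So its part with modulation
at least $d$ is $O(d^{-1/2})$ in $L^2$. The rest is bounded in $V^2\subset U^4$,
and therefore satisfies the $L^4$ Strichartz estimate, also for square functions
over disjoint frequency sets. Take $d=N^{1/2}$, and let $M_1,M_2$ be the spatial
frequencies of $\eta$ and $\xi$. Either both are $O(N)$, or $M_1\approx M_2=M$
is much larger than $N$. If the two directions lie in a cap of radius $\theta$,
the null structure gains a factor $\theta$.

For the low modulation part, the support of $\widehat B$ forces
$\theta^2\lesssim dN/(M_1M_2)$. Decompose into caps of this size and use
$L^2\times L^4\times L^4$. Each pair $M_1,M_2$ contributes
$\min(dN,M_1M_2)^{1/2}$, and the large $M$ are summed by the Cauchy-Schwarz
inequality. The total is $O(N^{3/4}\log^2(2N))$.

For the high modulation part, note that $B\in L^\infty_tL^2_x$. By the
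$L^3_tL^\infty_x$ Strichartz estimate and Bernstein's inequality,
$\norm{B\eta}_{L^2}\lesssim\min(M^{7/6},N^{3/2})$ for $\eta$ of frequency $M$. So
the frequencies $O(N)$ contribute $N^{7/6-1/4}$. For large $M$, the directions
either make an angle $O(N/M)$, or are nearly opposite, in which case $\xi$ has
modulation $\approx M$. The contribution is
$(N^{3/4}M^{-1}+M^{-1/2})\min(M^{7/6},N^{3/2})$, and the sum over $M$ is
$O(N^{27/28})$.
\end{proof}

Let $\norm\xi_Y\le1$ and $\norm{\eta_3}_2\le1$. We estimate the two bilinear forms
$$
 T_1(f,\eta)=\int\Phi[f]\,\bar\eta\xi,\qquad
 T_2(\eta_1,\eta_2)=\int G(\bar\eta_1\eta_2)\,\bar\eta_3\xi .
$$
For $T_1$, the role of the profile of the first wave is played by
$|D_s|^{1/2}f$. Let the two waves have frequencies $\mu$ and $N\mu$, in either
order, with $N\ge1$. Make a Whitney decomposition of their directions into pairs
of caps $\kappa\sim\kappa'$ of radius $\theta$ at distance $\approx\theta$, and
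pass to the frame $g_{\mu,\kappa}$. The product of the two waves then has
spacetime frequency of size $O(N)$, at distance $\approx1$ from the cone. In this
frame we have two bounds.

First, $T_1$ and $T_2$ are $O(N^{-\delta})$ for profiles of unit $L^2$ norm. For
$T_1$, solve $\D\chi=\Phi\eta$ by $\chi=i\square^{-1}((\slashed\partial\Phi)\eta)$.
If $\Phi$ has frequency $N_0\in\{1,N\}$, Theorem \ref{Wolff} gives
$\norm{\D\chi}_{L^2}\lesssim N_0^{-1/2}$ and
$\norm\chi_{L^2}\lesssim N_0^{1/2}N^{-1}$. So
$|T_1|\le\norm\chi_X\lesssim N^{-1/2}$ by \eqref{trace}. For $T_2$, we have
$\norm{G(\bar\eta_1\eta_2)}_{L^2}\lesssim N^{-1}$, and we use Lemma
\ref{Modulation}.

Second, both forms are $O(N^C\beta_{\mu,\kappa}(\xi)^\delta)$ for profiles of
unit $L^p_\omega L^2_s$ norm. Indeed, let $Q$ be a smooth projection on the
Fourier support just described. Then $Q\xi$ and $Q(\bar\eta_3\xi)$ are $O(N^C)$
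in $L^2$, by \eqref{trace} and Lemma \ref{Modulation}. They are
$O(N^C\beta_{\mu,\kappa}(\xi)^\delta)$ in $L^\infty$, by Lemma \ref{DivCurl}. We
interpolate to $L^{p'}$ and use Theorem \ref{Wolff}.

Interpolate between these two bounds, close to the first, and return to the
original frame. For a new $p<2$, each piece is bounded by
$$
 N^{-\delta}\,\beta_{\mu,\kappa}(\xi)^\delta\,a_\kappa\,a'_{\kappa'},\qquad
 a_\kappa=\theta^{1-2/p}\norm A_{L^p(\kappa;L^2_s)},
$$
where $a$ and $a'$ are formed from the two profiles. For every $p_1>2$,
\begin{equation}\label{caps}
 \sum_\theta\norm{a_\kappa}^2_{\ell^{p_1}_\kappa}\lesssim\norm A_{L^2}^2 .
\end{equation}
To see this, use the decreasing rearrangement to write
$\norm{A(\cdot,\omega)}_{L^2_s}$ as a sum of functions bounded by $2^im_i$ and
supported on sets of measure $O(4^{-i})$, with $\sum m_i^2\lesssim\norm A^2_{L^2}$.
For $\theta=2^{-l}$, the $i$th function contributes $O(2^{-\delta|i-l|}m_i)$; use
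its $L^p$ norm if $i>l$, and its $L^{p_1}$ norm otherwise.

By H\"older's inequality in $\kappa$, \eqref{count} and \eqref{caps}, the sum over
all caps is bounded by
$$
 N^{-\delta}\sup_\kappa\beta_{\mu,\kappa}(\xi)^\delta\,
 \norm A_{L^2}\norm{A'}_{L^2}.
$$
Summing over the two frequencies, we get
\begin{equation}\label{T12}
 |T_1|\lesssim\beta(\xi)^\delta\norm f_{\dot H^{1/2}}\norm\eta_2,\qquad
 |T_2|\lesssim\beta(\xi)^\delta\norm{\eta_1}_2\norm{\eta_2}_2 .
\end{equation}
If $\xi=\one_P\eta'$, we may also decompose $\eta'$ in frequency and use the
second part of \eqref{count}. There is then a gain in both frequency ratios, so
$|T_1|\lesssim\norm f_{\dot B^{1/2}_{2,\infty}}\norm\eta_2\norm{\eta'}_2$. By
duality and Lemma \ref{Atoms}, this is \eqref{B2}.

For \eqref{B3}, by symmetry and time reversal it suffices to gain the factor
$\beta(\psi_4)^\delta$. By Lemma \ref{Atoms} we may take
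$\bar\psi_1\psi_2=\one_PF$ with $F=\bar\eta_1\eta_2$, and
$\psi_3=\one_{P'}\eta_3$. Since $G^*(\one_{P^c}F)$ vanishes in $P$,
$$
 G(\one_PF)=\one_P\bigl(GF-\Phi[\Rad(\one_{P^c}F)]\bigr).
$$
Now apply \eqref{T12} with $\xi=\one_{P\cap P'}\psi_4$, and use \eqref{B2} and
\eqref{beta}. \qed

\end{document}
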